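\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\re}{\operatorname{Re}}

\title[The $K(\pi,1)$ conjecture for Shephard groups]{Nonpositive curvature and the $K(\pi,1)$ conjecture for Shephard groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Shephard group is the quotient of an Artin group by prescribed powers of its standard generators. Coxeter groups and Artin groups are the two extreme cases. We prove the $K(\pi,1)$ conjecture, in its orbifold form, for every Shephard group, and we show that the Deligne complex of every Shephard group is $\CAT(0)$. When the generators have finite order, we determine exactly which Shephard groups are $\CAT(0)$ and which are hyperbolic.

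The link condition is verified in all dimensions at once by a deformation. We show that the spherical cone metrics defined by Dunkl connections decrease as the parameter grows, and that the $\CAT(1)$ property propagates backwards along such a family.
\end{abstract}

\maketitle

\section{Introduction}

Nonpositive curvature entered the theory of Coxeter groups with Moussong's theorem that the Davis complex is $\CAT(0)$ \cite{Mou}. Charney and Davis \cite{CD} transported Moussong's metric to the Deligne complex of an Artin group. They conjectured that it is again $\CAT(0)$, and showed that this would imply the $K(\pi,1)$ conjecture. The obstacle is the link condition, which asks one to exclude short closed geodesics in piecewise spherical complexes of arbitrary dimension.

Much later work goes around this obstacle. Paolini and Salvetti \cite{PS} settled the $K(\pi,1)$ conjecture in Euclidean type using dual Garside structures. Haettel and Huang \cite{HH} found Garside structures on $A\times\Z$ for a class of Artin groups $A$, and used polyhedral norms in place of Euclidean ones. Other combinatorial forms of curvature appear in \cite{HP,HoH}. Recently OpenAI \cite{OAI} proved the $K(\pi,1)$ conjecture for all Artin groups by means of a categorical action. That proof gives no curvature bound. As Hoda and Huang point out \cite{HoH}, it also does not reach Shephard groups, the common generalization of Artin groups and Coxeter groups.

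In this article we verify the link condition itself, for all Shephard groups.

\subsection{Shephard groups}

Let $(W,S)$ be a Coxeter system with $S$ finite and Coxeter matrix $(m_{st})$, and let $A$ be its Artin group. Choose orders $p_s\in\{2,3,\dots,\infty\}$, with $p_s=p_t$ whenever $m_{st}$ is odd. The associated \emph{Shephard group} is
$$G=A/\langle\!\langle s^{p_s}\mid s\in S,\ p_s<\infty\rangle\!\rangle .$$
We get $W$ if all orders are $2$, and $A$ if all are infinite. Other examples are graph products of cyclic groups, the symmetry groups of regular complex polytopes, and Coxeter's quotients $B_n/\langle\!\langle\sigma_1^p\rangle\!\rangle$ of the braid groups. For $T\subset S$, we write $G_T$ for the Shephard group defined by the restricted data. We call $T$ \emph{spherical} if $W_T$ is finite. The group $G_T$ may then be finite or infinite.

Let $U\subset V_\R=\R^S$ be the interior of the Tits cone, and let $M=U+iV_\R$. The stabilizer in $W$ of a point of $M$ is conjugate to a spherical $W_T$. Let $M_p\subset M/W$ be the open set where the corresponding group $G_T$ is finite. It is naturally an orbifold with local groups $G_T$. When all orders are infinite, $M_p$ is the usual hyperplane complement modulo $W$.

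\begin{mthm}[= Theorem~\ref{thm:kpi1}]\label{A}
For every Shephard group $G$, the orbifold $M_p$ is the quotient of a contractible manifold by a properly discontinuous action of $G$.
\end{mthm}

The \emph{Deligne complex} $\DD$ of $G$ is the realization of the poset of cosets of the spherical $G_T$. The \emph{Shephard complex} $\Delta_S$ has the cosets of the groups $G_{S\setminus\{s\}}$ as vertices. See Section~\ref{sec:complexes} for the definitions.

\begin{mthm}[= Theorem~\ref{thm:deligne}]\label{B}
For every Shephard group $G$, the Moussong metric on $\DD$ is $\CAT(0)$. If $W$ is hyperbolic, then $\DD$ also has an invariant $\CAT(-1)$ metric. Moreover:
\begin{enumerate}
\item every $G_T$ embeds in $G$, and $G_T\cap G_{T'}=G_{T\cap T'}$;
\item every finite subgroup of $G$ is conjugate into a finite $G_T$;
\item if $W$ is infinite, then $\Delta_S$ is contractible.
\end{enumerate}
\end{mthm}

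For an irreducible spherical subset $T$, put
$$a_T=\frac1{|T|}\sum_{r}\Big(1-\frac2{p_r}\Big),$$
where $r$ runs over the reflections of $W_T$, and $p_r=p_s$ if $r$ is conjugate to $s$. The group $G_T$ is finite if and only if $a_T<1$. We obtain a full extension of Moussong's theorem.

\begin{mthm}[= Theorem~\ref{thm:moussong}]\label{C}
Assume that all the orders $p_s$ are finite. Then $G$ is a $\CAT(0)$ group if and only if $a_T<1$ for every irreducible spherical $T$. It is hyperbolic if and only if, in addition, $W$ is hyperbolic.
\end{mthm}

Here is how these statements compare with earlier work.
\begin{enumerate}
\item Goldman \cite{Gol1} proved that $G$ is $\CAT(0)$ when all spherical $G_T$ are finite, provided none is of type $A_4$ with order $3$. In \cite{Gol2} she proved that $\DD$ is $\CAT(0)$ in dimension $2$, and found the obstruction in Theorem~\ref{C} for $|T|=2$.
\item Hoda and Huang \cite{HoH} prove that $\Delta_S$ is contractible for tree diagrams outside three families. They assume conditions on $4$-cycles and $6$-cycles in certain links, and that all finite orders are even. Theorem~\ref{B} needs no hypothesis on the diagram, the links or the orders.
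\item When all orders are infinite, Theorem~\ref{A} is the theorem of \cite{OAI}, and Theorem~\ref{B} is the statement conjectured in \cite{CD}. We use neither \cite{OAI} nor Deligne's theorem \cite{Del}.
\end{enumerate}

\subsection{Branched covers of reflection arrangements}

Everything follows from one local statement. Suppose that $W$ is finite, and let $V^\circ$ be the complement of the mirrors in its complexified reflection representation. Let $Y$ be the completion, for the Euclidean length metric, of the cover of $V^\circ/W$ with group $G$.

\begin{mthm}[= Theorem~\ref{thm:spherical}]\label{D}
For every finite $W$ and all orders $p_s$, the cone $Y$ is $\CAT(0)$ and the piecewise spherical complex $\Delta_S$ is $\CAT(1)$.
\end{mthm}

For infinite orders, the first assertion is Allcock's conjecture \cite{All}. Panov and Petrunin proved it in rank $3$ \cite{PP16}, and recently excluded geodesic loops in type $A$ \cite{PP26}. Charney proved the second assertion for the four-strand braid group \cite{Cha}.

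To prove Theorem~\ref{D}, we deform the metric. Couwenberg, Heckman and Looijenga \cite{CHL} constructed flat K\"ahler cone metrics $h_t$ on $V^\circ$, with $h_0$ Euclidean, whose cone angles along the mirrors decrease with $t$. We increase $t$ until one of two things happens: the angles in the cover reach $2\pi$, and its unit sphere becomes round; or the unit sphere collapses. Short geodesic bigons cannot survive to either end. The main point, Theorem~\ref{thm:mono}, is that after a suitable isotopy the metrics on the unit spheres \emph{decrease} with $t$. A short bigon at $t=0$ therefore stays short, and we show that it stays nontrivial. Monotonicity comes from an area inequality on complex lines. The argument is run in an orbispace, so it also proves that parabolic subgroups embed.

We do not construct Garside structures, and we do not decide whether the Euclidean metric on the dual braid complex, of the kind discussed in \cite{HH}, is $\CAT(0)$.

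\subsection{Structure of the article}
Section~\ref{sec:background} fixes notation and states the result we need from \cite{CHL}. Section~\ref{sec:criterion} gives the deformation criterion. Sections~\ref{sec:local} and~\ref{sec:mono} establish the local structure and the monotonicity of the metrics $h_t$. Section~\ref{sec:spherical} treats finite $W$, and Section~\ref{sec:general} the general case.

\section{Background}\label{sec:background}

\subsection{Complexes associated with Shephard groups}\label{sec:complexes}

Let $K$ be a space with a closed subspace (a face) for each $s\in S$. For $x\in K$, let $T(x)$ be the set of $s$ whose face contains $x$. We write $\mathcal U(G,K)$ for the quotient of $G\times K$ in which $(g,x)\sim(g',x)$ when $g^{-1}g'$ lies in the image of $G_{T(x)}$; see \cite{Dav}.

If $K$ is a simplex with facets indexed by $S$, we get the Shephard complex $\Delta_S$. For finite $W$, we give $K$ the shape of a spherical Weyl chamber. If $K$ is the fundamental chamber of the Davis complex $\Sigma_W=\mathcal U(W,K)$, we get the Deligne complex $\DD$. Moussong \cite{Mou} gave $\Sigma_W$ a piecewise Euclidean $\CAT(0)$ metric, and a piecewise hyperbolic $\CAT(-1)$ metric when $W$ is hyperbolic. Each restricts to $K$ and induces a metric on $\DD$.

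\subsection{Dunkl connections}\label{sec:dunkl}

Suppose $W$ is finite of rank $n$, acting on $V=V_\R\otimes\C$. Hermitian forms are linear in the first variable. Let $\Phi$ be the set of positive unit roots, and write $\alpha(z)=\langle z,\alpha\rangle$. We have $\pi_1(V^\circ/W)=A$, and the standard generators are meridians of the mirrors \cite{Bri}. Put $k_\alpha=1-2/p_\alpha$, where $p_\alpha$ is the order attached to the reflection in $\alpha$.

In the rest of this section, and in Sections~\ref{sec:local} and~\ref{sec:mono}, we assume:
\begin{equation}\tag{$*$}
\text{$W$ is finite and irreducible, and $p_s\geq3$ for all $s$.}
\end{equation}
Put $a=a_S$. By Schur's lemma, $\sum_\alpha k_\alpha\alpha(v)\alpha=av$. If $T\subsetneq S$ is irreducible, then some vector in the span of its roots is not orthogonal to all the other roots. Evaluating on this vector gives
\begin{equation}\label{eq:strict}
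a_T<a.\qquad\text{In particular } k_\alpha<a\text{ for all $\alpha$, if }n\geq2.
\end{equation}
The \emph{Dunkl connection} on the tangent bundle of $V^\circ$ is
$$\nabla^t=d-t\Omega,\qquad \Omega_z(v)v'=\sum_{\alpha\in\Phi}k_\alpha\frac{\alpha(v)\alpha(v')}{\alpha(z)}\,\alpha .$$
Let $e$ be the Euler field, $e(z)=z$. Then $\Omega(v)e=av$.

\begin{thm}[{\cite[Section 2, Theorem 3.1 and the construction of invariant forms in Section 3]{CHL}}]\label{thm:CHL}
Let $n\geq2$. The connection $\nabla^t$ is flat and torsion-free. For $t\in[0,1/a]$ there is a $W$-invariant $\nabla^t$-parallel Hermitian form $h_t$ on $V^\circ$, depending smoothly on $t$, with $h_0=\langle\,,\rangle$. It is positive definite for $t<1/a$. For $t=1/a$ it is positive semidefinite with kernel $\C e$.
\end{thm}

For $n=1$ and $ta<1$ we take $h_t=|z|^{-2ta}|dz|^2$.

Let $ta<1$. The field $x_t=e/(1-ta)$ satisfies $\nabla^tx_t=\mathrm{id}$. Put $\varphi_t=h_t(x_t,x_t)$. Expressing $x_t$ in a local parallel orthonormal frame gives a holomorphic local isometry $D_t$ to $\C^n$, with
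\begin{equation}\label{eq:dev}
\varphi_t=|D_t|^2,\qquad \partial_v\partial_vD_t=-t\,dD_t(\Omega(v)v),\qquad dD_t(e)=(1-ta)D_t .
\end{equation}
Thus $h_t=\partial\bar\partial\varphi_t$ and $\varphi_t(\lambda z)=|\lambda|^{2-2ta}\varphi_t(z)$. The space $(V^\circ,h_t)$ is the metric cone over $\{\varphi_t=1\}$, without its apex.

\section{A deformation criterion for the $\CAT(1)$ property}\label{sec:criterion}

By an \emph{orbispace} we mean a Hausdorff, complete \'etale groupoid of local isometries of a length space, as in \cite[Chapter III.$\mathcal G$]{BH}. Paths are paths in the groupoid, with endpoints in its charts. In particular, the constant loops at a point are the elements of its isotropy group. A complete length space is an orbispace with trivial isotropy. All homotopies fix the endpoints.

A path is \emph{short} if its length is less than $\pi$, and a homotopy is short if all its paths are. The next lemma is a form of the Cartan--Hadamard argument of Alexander and Bishop \cite{AB}, and is close to Bowditch's theory of shrinkable loops \cite{Bow}.

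\begin{lem}\label{lem:straight}
In a locally $\CAT(1)$ orbispace, each short path $\gamma$ has a \emph{straightening} $\bar\gamma$, a short local geodesic with the same endpoints, such that:
\begin{enumerate}
\item $\bar\gamma=\gamma$ if $\gamma$ is a local geodesic;
\item $\gamma$ is homotopic to $\bar\gamma$ through paths no longer than $\gamma$;
\item paths joined by a short homotopy have the same straightening.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma$ be a short local geodesic. Cover it by a chain of small balls in charts, and glue consecutive balls along their intersections. By Reshetnyak's theorem the result is $\CAT(1)$. The path $\sigma$ lifts to a geodesic in it, and a neighborhood of this lift maps locally isometrically to the orbispace. This is patchwork along a geodesic \cite[Chapter 9]{AKP}.

It follows that the endpoint map is \'etale on the space $\mathcal E$ of short local geodesics issuing from a given point. This space is Hausdorff, as in the proof of \cite[Theorem III.$\mathcal G$.2.15]{BH}. When the endpoint moves with unit speed, the length of the geodesic changes at rate at most $1$. The points of the geodesic move with a speed that is bounded as long as its length stays away from $\pi$.

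By these bounds and completeness, $\gamma$ lifts to a path $(\sigma_u)_{u\in[0,1]}$ in $\mathcal E$ starting at the trivial geodesic, and $\sigma_u$ is no longer than $\gamma|_{[0,u]}$. Put $\bar\gamma=\sigma_1$. Property (1) holds by uniqueness of lifts. The concatenations of $\sigma_u$ with $\gamma|_{[u,1]}$ give (2). Every path of a short homotopy lifts, so the monodromy theorem gives (3).
\end{proof}

\begin{pro}\label{pro:criterion}
Let $J$ be an interval with least element $0$. Let $(d_t)_{t\in J}$ be locally $\CAT(1)$ length metrics on an orbispace $\OO$. Assume that there is a continuous function $f$ on $J$ with
$$d_{t'}\leq d_t\leq \exp\big(f(t')-f(t)\big)\,d_{t'}\qquad(t\leq t').$$
\begin{enumerate}
\item If $\OO$ is a space and $d_t$ is $\CAT(1)$, then $d_s$ is $\CAT(1)$ for all $s\leq t$.
\item Suppose that $d_t\leq\epsilon_td_0$, with $\inf_t\epsilon_t=0$. Then the isotropy groups of $\OO$ inject in $\pi_1(\OO)$. If $\OO$ is a simply connected space, then every $d_s$ is $\CAT(1)$.
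\end{enumerate}
\end{pro}

\begin{proof}
Let $\gamma,\gamma'$ be local geodesics for $d_s$ with the same endpoints, of length at most $\ell<\pi$. Suppose that they are joined by a $d_t$-short homotopy for some $t\geq s$. We claim that $\gamma=\gamma'$.

Subdivide $s=t_0\leq\dots\leq t_m=t$ so that $\exp(f(t_j)-f(t_{j-1}))\,\ell<\pi$ for all $j$. Both paths have $d_{t_j}$-length at most $\ell$. If they are joined by a $d_{t_j}$-short homotopy, then by Lemma~\ref{lem:straight} they are joined by a homotopy through paths of $d_{t_j}$-length at most $\ell$. This homotopy is $d_{t_{j-1}}$-short. By descending induction there is a $d_s$-short homotopy, and Lemma~\ref{lem:straight} gives the claim.

In case (1), any two such paths have the same $d_t$-straightening, so the claim applies to them. In case (2), two homotopic rectifiable paths are homotopic through paths of bounded length, as one sees by replacing the paths of a homotopy with broken geodesics. Such a homotopy is $d_t$-short for some $t$. So the claim applies whenever $\gamma$ and $\gamma'$ are homotopic. For constant loops, this says that the isotropy groups inject.

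In both statements about spaces, we now know that short local geodesics for $d_s$ are determined by their endpoints. By Lemma~\ref{lem:straight} and its proof, they are minimizing, they join any two points at distance less than $\pi$, and they vary continuously. Alexandrov's patchwork \cite[Proposition II.4.9]{BH} shows that $d_s$ is $\CAT(1)$.
\end{proof}

\section{Local structure of the Dunkl metrics}\label{sec:local}

Assume $(*)$ and $n\geq2$. Let $z_0\in V\setminus\{0\}$. After moving it by $W$, its stabilizer is $W_T$ with $T\subsetneq S$. Let $T_1,\dots,T_r$ be the components of $T$, and put $a_i=a_{T_i}$. Write $V=V_0\oplus V_1\oplus\dots\oplus V_r$, where $V_0$ is fixed by $W_T$ and $V_i$ is spanned by the roots of $T_i$. A superscript $i$ refers to the objects of Section~\ref{sec:dunkl} for $T_i$. By \eqref{eq:strict}, we have $ta_i<1$ for all $t\in[0,1/a]$. Let $\Omega^T=\bigoplus_i\Omega^i$, and let
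$$\hat h_t=\langle\,,\rangle|_{V_0}\oplus h^1_t\oplus\dots\oplus h^r_t .$$

Product decompositions of the following kind appear in \cite{CHL,dBP}. We include a proof because we need the dependence on $t$.

\begin{pro}\label{pro:chart}
Let $t_0\in[0,1/a]$. For $t$ near $t_0$ there are $W_T$-equivariant holomorphic coordinates $w=\Psi_t(z)=(w_0,\dots,w_r)$ centered at $z_0$, defined on a fixed neighborhood and smooth in $t$, in which
$$\nabla^t=d-t\Omega^T,\qquad h_t=q_t\oplus\bigoplus_i\lambda_i(t)h^i_t,\qquad e=z_0+(1-ta)\Big(w_0+\sum_ix^i_t\Big).$$
Here $q_t$ is a constant Hermitian form on $V_0$, and both $q_t$ and the scalars $\lambda_i(t)$ are smooth in $t$.
\end{pro}

\begin{proof}
Start with $w=z-z_0$. Then $\Omega-\Omega^T$ is holomorphic near $w=0$. Also $\Omega^T(w)$ is the constant endomorphism $R$ which is $0$ on $V_0$ and $a_i$ on $V_i$.

Let $E$ be $V$ or $\End V$. If $u$ is an equivariant holomorphic $E$-valued function, then $\nabla^tu$ is holomorphic. Indeed, on the mirror of $\alpha$ the value of $u$ is fixed by the reflection, so the residue of the connection kills it.

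Let $\beta$ be an equivariant holomorphic $\nabla^t$-closed $E$-valued $1$-form, and let $u_0\in E^{W_T}$. We claim that $\nabla^tu=\beta$, $u(0)=u_0$ has a unique holomorphic solution. First solve $\nabla^t_wu=\beta(w)$. In degree $0$ this reads $tR\cdot u_0=0$, which holds. In degree $j\geq1$ it prescribes $(j-tR)\cdot u_j$ in terms of lower degrees, and $tR$ acts on $E$ with eigenvalues in $(-1,1)$. So there is a unique formal solution, and it is equivariant. It converges, analytically in $t$, since on each line through $0$ the equation has a regular singular point. The holomorphic form $\xi=\nabla^tu-\beta$ is closed and satisfies $\xi(w)=0$. Hence its covariant Lie derivative along $w$ vanishes. If its coefficients vanished to order exactly $j$, the lowest term would be killed by $j+1-tR$. So $\xi=0$, which proves the claim.

The claim gives a parallel endomorphism $P$ with $P(0)=1-tR$. As $\nabla^t$ is torsion-free, $P$ is closed as a $V$-valued $1$-form. So there is a vector field $u$ with $\nabla^tu=P$ and $u(0)=0$. Its linear part is $w$, and its flow preserves $\nabla^t$. By Poincar\'e's linearization theorem, there is a unique chart $\Psi_t$ tangent to the identity in which $u=w$. It is equivariant and analytic in $t$. Equivariance shows that it preserves the mirrors and the residues. So in this chart $\nabla^t-(d-t\Omega^T)$ is a holomorphic tensor of type $(1,2)$. It is invariant under dilations, hence zero.

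The formula for $e$ follows from the uniqueness in the claim. Finally write $h_t=\hat h_t(Q\,\cdot,\cdot)$, where $Q$ is parallel and equivariant off the mirrors. Near a generic point of a mirror, apply the chart just constructed with $|T|=1$. The monodromy in the quotient is a complex reflection with eigenvalue $\exp(i\pi(1-tk_\alpha))\neq1$, and $Q$ commutes with it. So $Q$ is block diagonal and constant in that chart. By Hartogs' theorem, $Q$ is therefore holomorphic near $w=0$. Its value $Q(0)$ commutes with $W_T$, so it preserves $V_0$ and is scalar on each other $V_i$. The constant field $Q(0)$ is then parallel, and $Q=Q(0)$ by uniqueness.
\end{proof}

For $ta<1$, the last argument also applies at the origin, and shows that $h_t$ is unique up to a scalar. In the chart we have
\begin{equation}\label{eq:potential}
\varphi_t=\Big|\frac{z_0}{1-ta}+w_0\Big|^2_{q_t}+\sum_i\psi_i,\qquad \psi_i=\lambda_i(t)\,\varphi^i_t(w_i).
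\end{equation}
By induction on the rank, $\varphi_t$ extends to $V$, continuously in $(t,z)$, and is positive off the origin. The same induction shows that the completion of $(V^\circ,h_t)$ is $V$.

\begin{lem}\label{lem:bounded}
Let $\Theta$ be a $W_T$-equivariant holomorphic tensor of type $(1,j)$ on a ball about $w=0$. On a smaller ball, its $\hat h_t$-norm is at most a constant times the supremum of its Euclidean norm. If $Z$ is an equivariant holomorphic vector field, then $|d\psi_i(Z)|\leq C\psi_i$ near $0$. These bounds are locally uniform in $t$, and uniform over bounded families of $Z$.
\end{lem}

\begin{proof}
Off the mirrors, $\log|\Theta|_{\hat h_t}$ is plurisubharmonic, since $\hat h_t$ is flat. Near a generic point of the mirror of $\alpha$, in the chart of Proposition~\ref{pro:chart}, the norm weights the normal direction by $|\alpha|^{-tk_\alpha}$. By equivariance, a component of $\Theta$ with normal output either has a normal input or is divisible by $\alpha$. So $|\Theta|_{\hat h_t}$ is bounded there. Its logarithm thus extends plurisubharmonically across these points, and then across the remaining set of codimension $2$. The maximum principle, on small discs whose boundaries avoid the mirrors, gives the first assertion.

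For the second, fix all coordinates except $w_i$. The $V_i$-component $Z_i$ of $Z$ vanishes at $w_i=0$, so the fields $\delta^{-1}Z_i(\delta w_i)$, $0<\delta\leq1$, form a bounded family. The first assertion and homogeneity give $|Z_i|^2_{h^i_t}\leq C\varphi^i_t$. Since $d\varphi^i_t(Z_i)=2\re h^i_t(Z_i,x^i_t)$, the bound follows.
\end{proof}

\section{Monotonicity of the Dunkl metrics}\label{sec:mono}

We keep assumption $(*)$. Let $\Sigma^\circ$ be the intersection of $V^\circ$ with the Euclidean unit sphere. This section proves the following result.

\begin{thm}\label{thm:mono}
There is a $W$-equivariant isotopy $(F_t)_{0\leq t<1/a}$ of $V^\circ$, with $F_0=\mathrm{id}$ and $\varphi_t\circ F_t=\varphi_0/(1-ta)$, such that the Riemannian metrics $g_t=(1-ta)F_t^*\re h_t$ on $\Sigma^\circ$ satisfy
$$\Big(\frac{1-t'a}{1-ta}\Big)^2g_t\leq g_{t'}\leq g_t\quad(t\leq t'),\qquad\qquad g_t\leq C(1-ta)^{1/2}g_0 .$$
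\end{thm}

Note that $(\Sigma^\circ,g_t)$ is isometric to the unit sphere $\{\varphi_t=1\}$ of $(V^\circ,h_t)$. For $n=1$ a radial isotopy gives $g_t=(1-ta)^2g_0$, so the content is in $n\geq2$.

The variation of $g_t$ will be expressed by the complex quadratic form
$$b_t(v)=h_t(\Omega(v)v,e).$$

\subsection{An area inequality}

\begin{pro}\label{pro:key}
If $ta<1$, then $|b_t(v)|\leq a\,h_t(v,v)$ for every tangent vector $v$ to $V^\circ$.
\end{pro}

\begin{proof}
For $n=1$ we have equality. Let $n\geq2$. By continuity, we may assume that $t>0$, and that the line $\zeta\mapsto z+\zeta v$ meets the mirrors transversally at distinct points $\zeta_\alpha\in\C$. Put $\kappa=ta\in(0,1)$. Along this line let
$$u(\zeta)=\varphi_t(z+\zeta v),\qquad H(\zeta)=h_t(v,v).$$
By \eqref{eq:dev}, $u_{\zeta\bar\zeta}=H$ and $u_{\zeta\zeta}=-t\,b_t(v)/(1-\kappa)$. So we must show that
\begin{equation}\label{eq:goal}
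|u_{\zeta\zeta}|\leq\frac{\kappa}{1-\kappa}\,u_{\zeta\bar\zeta}.
\end{equation}
Each function $|\zeta-\sigma|^{2-2\kappa}$ satisfies \eqref{eq:goal} with equality. We will show that, up to affine terms, $u$ is a positive superposition of these functions.

By homogeneity, $h_t$ is comparable to $|\zeta|^{-2\kappa}h_0$ near infinity. By Proposition~\ref{pro:chart}, near $\zeta_\alpha$ we have $C^{-1}h_0\leq h_t\leq C|\zeta-\zeta_\alpha|^{-2tk_\alpha}h_0$.

\medskip
\emph{Step 1. For every $\zeta_0$ different from the $\zeta_\alpha$,}
\begin{equation}\label{eq:area}
\lim_{\epsilon\to0}\int_{|\zeta-\zeta_0|>\epsilon}\frac{H(\zeta)-H(\zeta_0)}{|\zeta-\zeta_0|^{4-2\kappa}}\,dA\leq0 .
\end{equation}
This is a twisted form of Gronwall's area theorem. Assume $\zeta_0=0$. On the plane punctured at $0$ and at the $\zeta_\alpha$, give the trivial bundle with fiber $V$ the metric $|\zeta|^{2\kappa}h_t$. Its Chern connection $\nabla=\nabla'+\bar\partial$ is flat. For a square integrable $1$-form $\eta$ with values in this bundle, set
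$$I(\eta)=\frac i2\int\langle\eta\wedge\eta\rangle=\|\eta^{1,0}\|^2-\|\eta^{0,1}\|^2 .$$

There is no nonzero square integrable holomorphic form $\theta(\zeta)\,d\zeta$. Indeed, $\theta$ would be regular at each $\zeta_\alpha$, have at most a simple pole at $0$, and be $O(|\zeta|^{-2})$ at infinity. Hence the forms $\nabla'\rho$, for $\rho$ a smooth compactly supported section, are dense among square integrable $(1,0)$-forms. If $\eta$ is closed, Stokes' theorem gives
$$I(\eta)=I(\eta-\nabla\rho)\leq\|\eta^{1,0}-\nabla'\rho\|^2 .$$
Therefore $I(\eta)\leq0$ for every closed square integrable $\eta$.

The form $\omega=\zeta^{-2}v\,d\zeta$ is closed, and square integrable away from $0$. Near $0$, write $v=\sum_jf_j\zeta^j$ in a $\nabla^t$-parallel orthonormal frame, so that $|f_0|^2=H(0)$. In the corresponding multivalued $\nabla$-parallel frame, $\omega=\sum_j f_j\zeta^{\kappa-2+j}d\zeta$. So $\omega$ has the local primitive
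$$\Pi=\sum_j\frac{f_j\,\zeta^{\kappa-1+j}}{\kappa-1+j},$$
which is a single-valued section. Let $\chi$ be a cutoff function equal to $1$ near $0$, and let $\eta=\omega-\nabla(\chi\Pi)$. For small $\epsilon$, Stokes' theorem gives
$$I(\eta)=\int_{|\zeta|>\epsilon}H\,|\zeta|^{2\kappa-4}dA+\pi\sum_j\frac{|f_j|^2\,\epsilon^{2(\kappa-1+j)}}{\kappa-1+j}.$$
The term $j=0$ equals $-H(0)\int_{|\zeta|>\epsilon}|\zeta|^{2\kappa-4}dA$, and the sum of the other terms tends to $0$. This proves \eqref{eq:area}.

\medskip
\emph{Step 2. There is a finite positive measure $\nu$ with $H(\zeta)=\int|\zeta-\sigma|^{-2\kappa}d\nu(\sigma)$.}

Inequality \eqref{eq:area} says that the fractional Laplacian $(-\Delta)^{1-\kappa}H$ is nonnegative off the points $\zeta_\alpha$. Let $\tau\geq0$ be a test function, and let $\chi_\delta$ be a cutoff function at scale $\delta$ about $\zeta_\alpha$. Then
$$|(-\Delta)^{1-\kappa}(\chi_\delta\tau)|\leq C\delta^2(\delta+|\zeta-\zeta_\alpha|)^{2\kappa-4}.$$
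Its integral against $H$ is $O(\delta^{2\kappa-2tk_\alpha})$, which tends to $0$ by \eqref{eq:strict}. So $(-\Delta)^{1-\kappa}H\geq0$ as a distribution on all of $\C$. The function $H$ is nonnegative and tends to $0$ at infinity. By the Riesz decomposition theorem for the fractional Laplacian \cite[Chapter I, \S6]{Lan}, it is the Riesz potential of a positive measure $\nu$. Since $|\zeta|^{2\kappa}H$ is bounded at infinity, Fatou's lemma shows that $\nu$ is finite.

\medskip
\emph{Step 3.} For $|\sigma|>1$, let $l_\sigma$ be the affine Taylor polynomial of $|\zeta-\sigma|^{2-2\kappa}$ at $\zeta=0$. For $|\sigma|\leq1$ let $l_\sigma=0$. The function
$$\tilde u(\zeta)=(1-\kappa)^{-2}\int\big(|\zeta-\sigma|^{2-2\kappa}-l_\sigma(\zeta)\big)\,d\nu(\sigma)$$
is continuous and $O(|\zeta|+|\zeta|^{2-2\kappa})$ at infinity. It satisfies $\tilde u_{\zeta\bar\zeta}=H$ and \eqref{eq:goal}. The difference $u-\tilde u$ is continuous, harmonic off a finite set, and $o(|\zeta|^2)$. So it is affine, and $u$ satisfies \eqref{eq:goal}.
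\end{proof}

Near the degenerate parameter we can say more.

\begin{lem}\label{lem:collapse}
Let $n\geq2$. For $t$ close enough to $1/a$, we have $|b_t(v)|\leq\frac a2h_t(v,v)$ for all tangent vectors $v$ with $h_t(v,e)=0$.
\end{lem}

\begin{proof}
Put $\epsilon=1-ta$. By homogeneity and compactness, it suffices to work in one chart of Proposition~\ref{pro:chart} with $t_0=1/a$. There the kernel of $h_{1/a}$ is spanned by the constant field $z_0$. So the covector $h_t(\cdot,e)$ has $\hat h_t$-norm $O(\epsilon)$, and $h_t$ is uniformly comparable to $\hat h_t$ on the constant subbundle $z_0^\perp$.

In the chart, $\Omega=\Omega^T+\Theta_t$, where $t\Theta_t$ is the difference between the trivial connections in $z$ and in $w$. So $\Theta_t$ is holomorphic and equivariant. For $v\in z_0^\perp$, Proposition~\ref{pro:key} for the $T_i$ and Lemma~\ref{lem:bounded} give
$$b_t(v)=\epsilon\sum_i\frac{\lambda_i(t)\,b^i_t(v_i)}{1-ta_i}+h_t(\Theta_t(v)v,e)=O(\epsilon)\,h_t(v,v).$$

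Next we show that $\varphi_t\to\infty$ uniformly near the unit sphere. By \eqref{eq:potential}, $\varphi_t=\epsilon^{-2}|z_0|^2_{q_t}+O(1)$ on the chart. So the oscillation of $\varphi_t$ on the unit sphere stays bounded. Suppose that $\varphi_t$ is bounded there along a sequence $t\to1/a$. These functions are plurisubharmonic on $V$ and homogeneous of degree $2\epsilon$. A subsequence then converges in $L^1_{\rm loc}$ to a bounded plurisubharmonic function on $V$, that is, to a constant. This contradicts $\partial\bar\partial\varphi_t=h_t\to h_{1/a}\neq0$.

Now write $v\in z_0^\perp$ as $v'+\mu e$, with $h_t(v',e)=0$. Then
$$h_t(\mu e,\mu e)=\frac{|h_t(v,e)|^2}{\epsilon^2\varphi_t}=o(1)\,h_t(v,v),\qquad b_t(v)=b_t(v')+a\mu^2h_t(e,e).$$
So $b_t(v')=o(1)\,h_t(v',v')$ uniformly. The map $v\mapsto v'$ is injective, so every vector orthogonal to $e$ is such a $v'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mono}}

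Let $n\geq2$, and let a dot denote $\partial/\partial t$. We take for $F_t$ the flow of
$$X_t=-\tfrac14\grad\dot\varphi_t ,$$
where the gradient refers to $\re h_t$. This is Moser's isotopy for the K\"ahler forms of the $h_t$.

\medskip
\emph{The variation of the metric.} Choose $D_t$ locally, smoothly in $t$, and use $y=D_t(z)$ as a coordinate. Define a holomorphic map $Q$ by $\dot D_t=Q(y)$. Differentiating \eqref{eq:dev} in $t$ gives
$$\dot\varphi_t=2\re\langle Q,y\rangle,\qquad d^2Q(v,v)=-\Omega(v)v,\qquad dQ\cdot y=Q-\frac{a}{1-ta}\,y .$$
So $X_t=-\frac12(Q+dQ^*y)$. Along a trajectory $z(t)$, the point $D_t(z(t))$ has velocity $N=\frac12(Q-dQ^*y)$. Hence
\begin{gather*}
\frac d{dt}\,\varphi_t(z(t))=2\re\langle N,y\rangle=\frac{a}{1-ta}\,\varphi_t,\\
2\re\langle dN(v),v\rangle=-\re\langle d^2Q(v,v),y\rangle=\frac{\re b_t(v)}{1-ta}.
\end{gather*}
The first identity gives $\varphi_t\circ F_t=\varphi_0/(1-ta)$. The second is the derivative of $F_t^*\re h_t$. So, as long as the flow exists,
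\begin{equation}\label{eq:gdot}
\dot g_t=F_t^*\re\,(b_t-a\,h_t).
\end{equation}

\medskip
\emph{Existence of the flow.} By the formula for $\varphi_t\circ F_t$, a trajectory stays in a compact subset of $V\setminus\{0\}$ over any compact subinterval of $[0,1/a)$. Suppose that it ceases to exist at a time $t_0<1/a$, in either direction. Then it accumulates at a point $z_0\neq0$ lying on a mirror.

Use the chart $w=\Psi_t(z)$ at $z_0$. Let $\tilde\varphi$ be the right side of \eqref{eq:potential}, as a function of $(t,w)$, and let $Z=\dot\Psi_t\circ\Psi_t^{-1}$. The field $Z$ is holomorphic and equivariant. The trajectory satisfies
$$\dot w=Z-\tfrac14\grad\big(\partial_t\tilde\varphi+d\tilde\varphi(Z)\big).$$
Write $x_i$ for the field $x^i_t=w_i/(1-ta_i)$. We have $\grad\psi_i=2x_i$ and $x_i\cdot\tilde\varphi=2\psi_i$. Differentiating the latter identity in $t$ gives $\partial_t\psi_i-\frac12x_i\cdot\partial_t\tilde\varphi=a_i\psi_i/(1-ta_i)$. Differentiating it along $Z$ gives $x_i\cdot d\tilde\varphi(Z)=2d\psi_i(Z)+d\tilde\varphi([x_i,Z])$. Therefore, along the trajectory,
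$$\frac{d\psi_i}{dt}=\frac{a_i}{1-ta_i}\,\psi_i-\frac12\,d\tilde\varphi([x_i,Z]).$$
The field $[x_i,Z]$ is holomorphic and equivariant. Its components other than the $i$-th are $W_{T_i}$-invariant in $w_i$ and vanish at $w_i=0$. So they are $O(|w_i|^2)$, hence $O(\psi_i)$. By Lemma~\ref{lem:bounded}, we get $|d\psi_i/dt|\leq C\psi_i$ for every $i$. The same lemma, applied to the $w_0$-derivatives of $Z$, shows that $\dot w_0$ is bounded.

So once the trajectory is close to $z_0$ at a time close to $t_0$, it remains in the chart, and each $\psi_i$ remains bounded below by a positive constant. It cannot accumulate at $z_0$. Thus $F_t$ is a diffeomorphism of $V^\circ$ for all $t<1/a$.

\medskip
\emph{The inequalities.} By \eqref{eq:gdot} and Proposition~\ref{pro:key},
$$-\frac{2a}{1-ta}\,g_t\leq\dot g_t\leq0 .$$
This integrates to the first pair of inequalities. A vector tangent to a level set of $\varphi_t$ has the form $v'+i\mu e$, with $h_t(v',e)=0$ and $\mu$ real. On it, $b_t$ takes the value $b_t(v')-a\mu^2h_t(e,e)$. So for $t$ near $1/a$, Lemma~\ref{lem:collapse} gives $\dot g_t\leq-\frac{a}{2(1-ta)}g_t$. This integrates to the last inequality. \qed

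\medskip
Since $h_t$ is unique up to a scalar, the construction is invariant under any finite group of unitary maps that preserves the mirrors and their orders.

\section{Shephard groups of spherical type}\label{sec:spherical}

\subsection{The irreducible case}

Assume $(*)$, and let $J=\{t\in[0,1]\mid ta<1\}$. For $t\in J$, let $Y_t$ be the completion, for $h_t$, of the cover of $V^\circ/W$ with group $G$. It is the Euclidean cone over its unit sphere $L_t$, and $Y_0=Y$.

\begin{pro}\label{pro:irreducible}
Under assumption $(*)$, the following hold.
\begin{enumerate}
\item The map $G_T\to G$ is injective for every $T\subset S$.
\item For every $t\in J$, the space $L_t$ is $\CAT(1)$, and hence $Y_t$ is $\CAT(0)$.
\item If $a<1$, then $L_1$ is a round sphere, and $G$ is finite.
\end{enumerate}
\end{pro}

\begin{proof}
We argue by induction on $n$. If $n=1$, then $L_t$ is a line when $p=\infty$. Otherwise it is a circle of length $p\pi(1-t(1-2/p))$, which is at least $2\pi$, with equality at $t=1$.

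Let $n\geq2$. We define an orbispace $\OO_t$ with underlying space $\{\varphi_t=1\}/W$. By Proposition~\ref{pro:chart} and \eqref{eq:potential}, a neighborhood in $V/W$ of a point with stabilizer $W_T$ is isometric to an open subset of the cone $V_0\times\prod_iV_i/W_{T_i}$. Moreover $\varphi_t$ is the squared distance to the apex. As a chart of $\OO_t$ we take the corresponding open subset of the unit sphere of $V_0\times\prod_iY^i_t$, with its action of $G_T$. These charts are compatible, by (1) for the $T_i$. They are locally $\CAT(1)$, by (2) for the $T_i$. The orbispace is Hausdorff, because a germ of deck transformation extends to a ball. It is complete, because the underlying space is compact.

Each chart is obtained from a small conical neighborhood in the underlying space as follows: take the cover of its regular part defined by the $p_\alpha$-th powers of the meridians, and complete it. The map $F_t$ induces a bi-Lipschitz map between the regular parts of $\OO_0$ and $\OO_t$. It preserves meridians and their orders, being isotopic to the identity. It therefore extends to the completions and lifts to the charts. So we may regard the $\OO_t$ as a single orbispace $\OO$ with a family of length metrics $d_t$. By Theorem~\ref{thm:mono}, this family satisfies the hypothesis of Proposition~\ref{pro:criterion}, with $f(t)=-\log(1-ta)$.

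The natural map $A\to\pi_1(\OO)$ factors through $G$. So (1) follows if the isotropy groups $G_T$ inject in $\pi_1(\OO)$. If $a\geq1$, they do so by Proposition~\ref{pro:criterion}(2), since $d_t\leq C(1-ta)^{1/4}d_0$ and $J=[0,1/a)$. If $a<1$, then all $a_i<1$, and by (3) for the $T_i$ the charts of $\OO_1$ are open subsets of a round sphere. A compact spherical orbifold is developable \cite[Chapter III.$\mathcal G$]{BH}, so the isotropy groups inject in this case too.

By (1), the space $L_t$ is locally isometric to the charts of $\OO_t$. So the $L_t$ form a single space with a family of locally $\CAT(1)$ metrics, to which Proposition~\ref{pro:criterion} applies. This space is simply connected. Indeed, every loop can be pushed into the regular part. The fundamental group of the regular part is generated by conjugates of the $s^{p_s}$, and each of these bounds a disc transverse to a mirror.

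If $a\geq1$, then (2) follows from Proposition~\ref{pro:criterion}(2). If $a<1$, then $L_1$ is a complete simply connected manifold of curvature $1$, hence a round sphere. This gives (3), and (2) follows from Proposition~\ref{pro:criterion}(1).
\end{proof}

Let $\mathbf z\in G$ be the \emph{full twist}, that is, the image of the loop $\theta\mapsto\exp(i\theta)z$, $0\leq\theta\leq2\pi$. It is central.

\begin{cor}\label{cor:collapse}
Assume $(*)$ and $a\geq1$. Then $L_0$ is weakly contractible, every finite subgroup of $G$ fixes a point of $L_0$, and $\mathbf z$ has infinite order.
\end{cor}

\begin{proof}
As $t\to1/a$, the $d_t$-diameter of any compact subset tends to $0$. In a $\CAT(1)$ space, a set of diameter less than $\pi/2$ lies in a contractible ball and has a circumcenter. This gives the first two assertions. The loop defining $\mathbf z$ is a local geodesic of length $2\pi(1-ta)$ in $\{\varphi_t=1\}$. If $\mathbf z^m=1$, then $L_t$ contains a closed geodesic of length $2\pi m(1-ta)$. This is impossible for $t$ near $1/a$.
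\end{proof}

The fixed point statement holds equally for finite groups acting on $L_0$ by lifts of unitary maps that preserve the mirrors and their orders, since they preserve every $d_t$.

\subsection{Arbitrary finite Coxeter groups}

For finite $W$, let $Y^{\rm f}\subset Y$ be the set of points with finite stabilizer in $G$. We write $Y_T$ and $Y_T^{\rm f}$ for the spaces associated with a subset $T\subset S$.

\begin{thm}\label{thm:spherical}
Let $W$ be finite, with arbitrary orders $p_s$.
\begin{enumerate}
\item Every $G_T$ embeds in $G$. The cone $Y$ is $\CAT(0)$, and $\Delta_S$ is $\CAT(1)$.
\item Let $W$ be irreducible. If $a_S<1$, then $G$ is finite and $Y$ is equivariantly homeomorphic to a linear representation of $G$. If $a_S\geq1$, the full twist has infinite order.
\item Every finite subgroup of $G$ is conjugate into a finite $G_T$.
\item The space $Y^{\rm f}$ is weakly contractible.
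\end{enumerate}
\end{thm}

\begin{proof}
Let $W'\lhd W$ be generated by the reflections $r$ with $p_r\geq3$. These are all the reflections of $W'$, as there is a character of $W$ equal to $-1$ exactly on the others. Let $G'$ be the Shephard group of $W'$ with the induced orders. Its irreducible factors satisfy $(*)$.

The cover $V^\circ/W'\to V^\circ/W$ is branched to order $2$ along the mirrors with $p_r=2$, and is unbranched along the others. So the kernel of $G\to W/W'$ is obtained from $\pi_1(V^\circ/W')$ by killing the meridians of the former mirrors and the $p_r$-th powers of the meridians of the latter. This kernel is therefore $G'$. The spaces $Y$ for $G$ and for $G'$ are completions of the same cover, up to a hypersurface, so they coincide. Thus $Y$ is the product of the fixed space of $W'$ and of cones $Y^j$ to which Proposition~\ref{pro:irreducible} applies. In particular it is $\CAT(0)$.

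Similarly, $G_T$ is an extension of $W_T/(W_T\cap W')$ by the Shephard group of the parabolic subgroup $W_T\cap W'$ of $W'$. The former embeds in $W/W'$ and the latter in $G'$. So $G_T$ embeds in $G$. Consequently, each point of $Y$ has stabilizer conjugate to some $G_T$, and near it $Y$ looks like $\C^{|S\setminus T|}\times Y_T$.

Let $C\subset V_\R$ be the closed Weyl chamber. The cone over $\Delta_S$ is $\mathcal U(G,C)$. We show that it is a $1$-Lipschitz retract of $Y$. The tube $\operatorname{int}(C)+iV_\R$ is a dense contractible open subset of $V^\circ/W$, and its lifts are indexed by $G$. On the lift indexed by $g$, send $z$ to $(g,\re z)$. Near a point whose real part lies in the open face of type $T$, only mirrors of $W_T$ are involved. So the lifts accumulating at a given point above it are indexed by elements of one coset of $G_T$. Hence the map extends to a $1$-Lipschitz map $Y\to\mathcal U(G,C)$. The lifts of $C$ provide a $1$-Lipschitz section, since $G_T$ fixes the face of type $T$. A $1$-Lipschitz retract of a $\CAT(0)$ space is $\CAT(0)$, provided it is geodesic. So $\Delta_S$ is $\CAT(1)$, and (1) is proved.

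If $W$ is irreducible, then $\sum_\alpha k_\alpha\alpha(v)\alpha=a_Sv$ still holds. So either $W'$ is trivial, or it has full rank and each of its factors has the same constant $a_S$. Assertion (2) now follows from Proposition~\ref{pro:irreducible}(3) and Corollary~\ref{cor:collapse}.

We prove (3) and (4) by induction on $|S|$. Both are clear if $G$ is finite, so assume that it is infinite. A finite subgroup permutes the factors $Y^j$. Choose a factor whose group is infinite. By Corollary~\ref{cor:collapse} and the remark after it, the stabilizer of this factor fixes a point of its unit sphere. Transporting that point to the other factors in the orbit gives a fixed point in $Y$ other than the apex. Its stabilizer is conjugate to a proper $G_T$, and (3) follows.

For (4), the space $Y^{\rm f}$ is a product of contractible factors and of factors $(0,\infty)\times L^{\rm f}$. Here $L$ is as in Corollary~\ref{cor:collapse}, and $L^{\rm f}\subset L$ is the set of points with finite stabilizer. The space $L$ has a basis of contractible conical open sets. Each meets $L^{\rm f}$ in a set homotopy equivalent to some $Y_T^{\rm f}$ of smaller rank, which is weakly contractible by induction. By McCord's theorem \cite[Theorem 6]{McC}, the inclusion $L^{\rm f}\to L$ is a weak equivalence. So $L^{\rm f}$ is weakly contractible.
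\end{proof}

\section{General Shephard groups}\label{sec:general}

Now let $(W,S)$ and the orders be arbitrary.

\begin{thm}\label{thm:deligne}
The Moussong metric on $\DD$ is $\CAT(0)$, and the piecewise hyperbolic one is $\CAT(-1)$ when $W$ is hyperbolic. Assertions (1), (2) and (3) of Theorem~\ref{B} hold.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:spherical}(1), the groups $G_T$, for $T$ spherical, form a simple complex of groups over the Davis chamber $K$. Its direct limit is $G$, and $K$ is contractible.

Let $x\in K$ and $T=T(x)$. Each Coxeter cell of $\Sigma_W$ containing $x$ is $W_T$-invariant. So the space of directions of $\Sigma_W$ at $x$ is the spherical join of the Coxeter sphere of $W_T$ with the space $\Lambda$ of directions fixed by $W_T$. The space $\Lambda$ is convex, hence $\CAT(1)$. In the local development at $x$, the space of directions is the join $\Delta_T*\Lambda$. It is $\CAT(1)$ by Theorem~\ref{thm:spherical}. By \cite[Theorem II.12.28]{BH}, the complex of groups is strictly developable, and its development $\DD$ is $\CAT(0)$, or $\CAT(-1)$ for the hyperbolic metric.

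Let $T\subset S$ be arbitrary, and let $\DD_T$ be the Deligne complex of $G_T$. The subcomplex $\Sigma_{W_T}\subset\Sigma_W$ is convex. So on spaces of directions, the natural map $\DD_T\to\DD$ has the form $\Delta_{T'}*\Lambda'\to\Delta_{T'}*\Lambda$, with $\Lambda'$ convex in $\Lambda$. It is thus a local isometry between $\CAT(0)$ spaces, hence an isometric embedding. Looking at the free orbit of vertices, we see that $G_T$ embeds in $G$.

The intersection $\DD_T\cap\DD_{T'}$ is convex, hence connected. It contains $\DD_{T\cap T'}$ and lies over the chamber of $W_{T\cap T'}$. But $\DD_{T\cap T'}$ is a connected component of the preimage of that chamber. So the two are equal, which gives $G_T\cap G_{T'}=G_{T\cap T'}$.

A finite subgroup fixes a point of $\DD$, so it is conjugate into a spherical $G_T$. Assertion (2) then follows from Theorem~\ref{thm:spherical}(3).

Finally, suppose that $W$ is infinite. The translates of the convex subcomplexes $\DD_{S\setminus\{s\}}$ cover $\DD$. A family of them intersects if and only if the corresponding cosets do. By (1), the nerve of this cover is $\Delta_S$. So $\Delta_S$ is homotopy equivalent to $\DD$, and is contractible.
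\end{proof}

\begin{thm}\label{thm:kpi1}
There is a contractible manifold with a properly discontinuous action of $G$, whose quotient orbifold is $M_p$.
\end{thm}

\begin{proof}
Let $M^\circ\subset M$ be the complement of the mirrors. By van der Lek's theorem \cite{vdL}, we have $\pi_1(M^\circ/W)=A$. Fix a complete $W$-invariant Riemannian metric on $M$, and let $\widehat M$ be the completion of the cover of $M^\circ/W$ with group $G$. The spherical $G_T$ embed in $G$. So above a point with stabilizer $W_T$, the space $\widehat M$ is locally $\C^{|S\setminus T|}\times Y_T$, with stabilizer conjugate to $G_T$. By Theorem~\ref{thm:spherical}(2), the set $\widehat M^{\rm f}$ of points with finite stabilizer is a manifold, on which $G$ acts properly discontinuously and locally linearly. Its quotient is $M_p$.

By Theorem~\ref{thm:spherical}(4) and McCord's theorem, $\widehat M^{\rm f}\to\widehat M$ is a weak equivalence. It remains to show that $\widehat M$ is contractible.

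The maps $x+iy\mapsto x+i\tau y$, for $0<\tau\leq1$, preserve $M^\circ$ and are locally Lipschitz, uniformly in $\tau$. So they lift to $\widehat M$, and the lifts extend continuously to $\tau=0$. This is a deformation retraction of $\widehat M$ onto the preimage of $U/W$. That preimage is $\mathcal U(G,C\cap U)$, where $C$ is the closed fundamental chamber of the Tits cone. The set $C\cap U$ is the union of the open faces of spherical type, and it deformation retracts onto a copy of $K$ in a way that preserves the closed faces \cite{CD,Dav}. Hence $\widehat M$ is homotopy equivalent to $\DD$, which is contractible.
\end{proof}

\begin{thm}\label{thm:moussong}
Assume that all the orders are finite. Then $G$ is $\CAT(0)$ if and only if $a_T<1$ for all irreducible spherical $T$. It is hyperbolic if and only if this holds and $W$ is hyperbolic.
\end{thm}

\begin{proof}
Suppose that $a_T\geq1$ for some irreducible spherical $T$. The subgroup $G_T$ has a central element $\mathbf z$ of infinite order. As it is generated by torsion elements, it has no nonzero homomorphism to $\R$.

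If $G$ acted geometrically on a $\CAT(0)$ space, then $\mathbf z$ would be hyperbolic. The action of $G_T$ on the line factor of its minimal set would give a homomorphism to $\R$ that is nonzero on $\mathbf z$ \cite[Theorem II.6.8]{BH}. If $G$ were hyperbolic, then $G_T$ would be virtually cyclic with infinite center, and would surject onto $\Z$. So $G$ is neither $\CAT(0)$ nor hyperbolic.

Suppose now that all $a_T<1$. Then all spherical $G_T$ are finite, and $G$ acts geometrically on $\DD$. By Theorem~\ref{thm:deligne}, $G$ is $\CAT(0)$, and it is hyperbolic if $W$ is.

For the converse, it suffices to embed $\Sigma_W$ isometrically in $\DD$. Let $\iota:W\to G$ be the section defined by reduced words. We have $\iota(ww')=\iota(w)\iota(w')$ when $w'\in W_T$ and $w$ is shortest in $wW_T$. So $\iota$ induces a map $\Sigma_W\to\DD$. On spaces of directions, it is the join of the identity of $\Lambda$ with the analogous map $j_T$ from the Coxeter sphere of $W_T$ to $\Delta_T$.

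We check by induction on $|T|$ that $j_T$ preserves distances, truncated at $\pi$. For $|T|=1$ this says that $s\neq1$ in $G_T$. For $|T|\geq2$, the map $j_T$ is locally isometric by induction. It therefore preserves distances, since local geodesics of length at most $\pi$ in the $\CAT(1)$ space $\Delta_T$ are minimizing.

So $\Sigma_W\to\DD$ is a local isometry between $\CAT(0)$ spaces, and is an isometric embedding. If $G$ is hyperbolic, then so are $\DD$, $\Sigma_W$ and $W$.
\end{proof}

\end{document}
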